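\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}

\newcommand{\AAA}{\mathcal{A}}
\newcommand{\III}{\mathcal{I}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\VVV}{\mathcal{V}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fj}{\mathfrak{j}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\ZZ}{\mathbb{Z}}

\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{A Schwarz lemma for crystalline Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

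\begin{abstract}
Over a smooth $p$-adic base of positive relative dimension, a
crystalline $\ZZ_p$-representation with Hodge-Tate weights $0$ and $1$
need not be the Tate module of a $p$-divisible group. We show that it
becomes one on every polydisc of radius at most $p^{-1/(p-1)}$, for
arbitrary ramification and arbitrary rank. More generally, for weights
in $[0,r]$ the local freeness of the associated prismatic $F$-crystal
is invariant under congruences modulo $(\zeta_p-1)^r$. This modulus is
optimal for all $p$ and $r$. As a corollary, rigid analytic maps to the
good reduction locus of a Siegel modular variety are Lipschitz with the
constant $p^{1/(p-1)}$, and no smaller constant works for all genera.
\end{abstract}

\maketitle

\section*{Introduction}

\renewcommand{\thelemma}{\Alph{lemma}}

Let $K$ be a complete discretely valued field of characteristic zero
with perfect residue field $k$ of characteristic $p$, with uniformiser
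$\pi$ and absolute ramification index $e$. The absolute value is
normalised by $|p|=p^{-1}$. Let $X$ be a smooth $p$-adic formal scheme
over $\OOO_K$ with generic fibre $X_\eta$. A $p$-divisible group over
$X$ is determined by its Tate module \cite{Tate}, and over the complete
local rings of $X$ the Tate module can be computed from the Dieudonn\'e
display by the equations of Lau \cite{Lau}. This note is concerned with
the converse problem: to decide which Galois representations are Tate
modules.

A necessary condition is that the representation is crystalline with
Hodge-Tate weights in $[0,1]$. For $X=\Spf\OOO_K$ this is also
sufficient, as was conjectured by Fontaine and proved by Breuil and
Kisin \cite{Breuil,Kisin}. Liu and Moon \cite{Liu-Moon} extend the
result to higher dimension when $e<p-1$, using the purity theorem of
Vasiu and Zink \cite{Vasiu-Zink}. For large $e$ it is false. The
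counterexamples go back to Raynaud, Ogus and Gabber; see
\cite[\S6]{deJong-Oort}, \cite{Vasiu-Zink}, and \cite[\S3.5]{DLMS}.

The problem makes sense in all weights. By Du, Liu, Moon and Shimizu
\cite{DLMS} and by Guo and Reinecke \cite{Guo-Reinecke}, a crystalline
$\ZZ_p$-local system $T$ on $X_\eta$ corresponds to an \emph{analytic}
prismatic $F$-crystal, whose value on a prism $(B,I)$ is a vector bundle
on the complement of $V(p,I)$. We say that $T$ has \emph{good reduction}
on $X$ if it comes from a prismatic $F$-crystal in finite projective
modules; this is called prismatically good reduction in \cite{IKY}.
For weights in $[0,1]$ it means that $T$ is the Tate module of a
$p$-divisible group over $X$; compare \cite[Corollary F]{Guo}.
Our main result holds with no condition on $p$, on $e$, or on the rank;
see Section \ref{Se-tubes}.

\begin{thm}
\label{Th-A}
Let $T$ be a crystalline $\ZZ_p$-local system on $X_\eta$ with
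Hodge-Tate weights in $[0,r]$, where $r\ge1$, and let $c\in\OOO_K$ with
\[
0<|c|\le p^{-r/(p-1)}.
\]
Let $f_0,f_1:Y\to X$ be morphisms of smooth formal $\OOO_K$-schemes
which are congruent modulo $c$. Then $f_0^*T$ has good reduction on $Y$
if and only if $f_1^*T$ has good reduction on $Y$.

In particular, $T$ has good reduction on the closed polydisc of radius
$|c|$ around every point of $X(\OOO_K)$. For $r=1$ it is the Tate module
of a $p$-divisible group over this polydisc.
\end{thm}

Here the polydisc is $\Spf\OOO_K\langle s_1,\dots,s_n\rangle$, mapped to
$X$ by $t_i=cs_i$ in \'etale coordinates $t_i$ which vanish at the given
point. The bound for $|c|$ is the absolute value of $(\zeta_p-1)^r$.
It follows that the integral $F$-crystal attached to the fibre of $T$ at
a classical point of $X_\eta$ is constant, up to extension of the
residue field, on all open polydiscs of radius $p^{-r/(p-1)}$.

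The radius cannot be enlarged, for any $p$ and $r$;
see Proposition \ref{Pr-example}.

\begin{thm}
\label{Th-B}
For every $K$, every $r\ge1$, and every integer $a\ge0$ with
$a+1<re/(p-1)$, there is a crystalline $\ZZ_p$-local system with
Hodge-Tate weights in $[0,r]$ on the closed unit disc over $K$ which
does not have good reduction on the closed disc of radius $|\pi^a|$
around zero.
\end{thm}

When $e$ tends to infinity these radii approach $p^{-r/(p-1)}$. For a
fixed field $K$ the two theorems determine the least admissible power of
$\pi$ up to an ambiguity of one. The rank of the examples is unbounded,
and we do not determine the best radius for a fixed rank.

\subsubsection*{Relation with hyperbolicity}

Let $\AAA_g$ be the $p$-adic completion of the moduli scheme over
$\OOO_K$ of principally polarised abelian varieties of dimension $g$
with a full level structure of some level $\ge3$ prime to $p$. Its
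generic fibre is the locus of good reduction. For two $\OOO_L$-valued
points $y,z$ of a formal scheme, with $L/K$ finite, let $d(y,z)\le1$ be
the least value of $|b|$ for $b\in\OOO_L$ such that $y\equiv z$
modulo $b$.

Over the complex numbers, the Ahlfors-Schwarz lemma bounds the
derivative of all holomorphic maps from a disc to a Siegel modular
variety. In the $p$-adic case, analogues of Borel's extension theorem
and of Brody hyperbolicity are proved in \cite{OSZ}. We obtain the
following quantitative statement; see Section \ref{Se-abelian}.

\begin{thm}
\label{Th-C}
For every rigid analytic map $f:X_\eta\to(\AAA_g)_\eta$ and all
classical points $y,z$ we have
\[
d(f(y),f(z))\le p^{1/(p-1)}\,d(y,z).
\]
No smaller constant works for all $K$, $X$, $g$, and $f$.
\end{thm}

\subsubsection*{The method}

The Breuil-Kisin module $M$ of $T$ is reflexive, and good reduction
means that it is projective. Let $\mu\in A_{\inf}$ be the usual lift of
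$\zeta_p-1$. The Frobenius of $M$ forces the multiplication by $\mu^r$
to factor through a free module after extension of scalars. Therefore
the singularities of $M$ can be recovered from its reduction modulo
$\mu^r$. But $A_{\inf}/\mu^r$ is again a prism, and it does not
distinguish between points which are congruent modulo $(\zeta_p-1)^r$.

Inequalities between an annihilator ideal and its Frobenius image are
used by Vasiu and Zink \cite{Vasiu-Zink} and by Li and Liu
\cite{Li-Liu}, and the role of $\mu$ is familiar from
\cite[\S4.3]{BMS}. The splitting of syzygies in Lemma \ref{Le-syzygy} is
a standard device in the theory of Cohen-Macaulay modules; see
\cite{Herzog-Popescu}. The new step is to combine these with the crystal
property over $A_{\inf}/\mu^r$.

\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\section{Analytic prismatic $F$-crystals}
\label{Se-crystals}

All prisms are bounded. For a prism $(B,I)$ let
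$U_B=\Spec B\setminus V(p,I)$. An analytic prismatic $F$-crystal $\MMM$
on $X$ consists of a vector bundle $\MMM_B$ on $U_B$ for each prism over
$X$, compatible with base change, and of an isomorphism
$\varphi^*\MMM[1/I]\cong\MMM[1/I]$. It has \emph{height $\le r$} if this
isomorphism comes from a map $\varphi^*\MMM\to\MMM$ with cokernel
annihilated by $I^r$. The cyclotomic character has Hodge-Tate weight
one. We use the following two results.

\begin{enumerate}
\item
The contravariant \'etale realisation is an equivalence between analytic
prismatic $F$-crystals of height $\le r$ on $X$ and crystalline
$\ZZ_p$-local systems on $X_\eta$ with weights in $[0,r]$. It commutes
with pull-back along morphisms of smooth formal schemes. The
$F$-crystals in finite projective modules form a full subcategory of the
analytic ones. See \cite[Theorem A and Proposition 3.7]{Guo-Reinecke}
and \cite[Theorem 1.3 and \S3.4]{DLMS}.
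\item
Under this equivalence, the $F$-crystals in finite projective modules of
height $\le1$ correspond to the Tate modules of $p$-divisible groups
over $X$. See \cite{ALB} and \cite[\S3.5]{DLMS}.
\end{enumerate}

In particular, good reduction is a Zariski local condition on $X$.

Let $W=W(k)$, let $\FS=W[[u]]$ with $\varphi(u)=u^p$, and let $E\in\FS$
be the minimal polynomial of $\pi$. Assume that $X=\Spf R$ where $R$ is
$p$-completely \'etale over $\OOO_K\langle t_1,\dots,t_n\rangle$. Then
$R=\OOO_K\otimes_WR_0$ for a unique $p$-completely \'etale
$W\langle t_1,\dots,t_n\rangle$-algebra $R_0$. We put
\[
\Lambda=R_0[[u]];\qquad\varphi(t_i)=t_i^p.
\]
This is a regular noetherian ring, flat over $\FS$, and all its maximal
ideals contain $(p,u)$. The relative Frobenius
$\FS\otimes_{\varphi,\FS}\Lambda\to\Lambda$ is finite free, with a basis
of monomials in the $t_i$.

The pair $(\Lambda,E)$ is a prism with $\Lambda/E=R$, which covers the
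final object of the prismatic topos of $X$. The coproduct
$\Lambda^{(m)}$ of $m+1$ copies of $\Lambda$ in the category of prisms
over $X$ is a prismatic envelope, and the structure maps
$p_1,\dots,p_{m+1}:\Lambda\to\Lambda^{(m)}$ are faithfully flat.
Crystals, analytic or not, are equivalent to their values on $\Lambda$
equipped with a descent datum over $\Lambda^{(1)}$. See
\cite[Proposition 3.13]{BS-Prisms}, \cite[\S2]{BS-Crystalline},
\cite[\S\S3.1--3.3]{DLMS}, and \cite[\S3]{Guo-Reinecke}; these facts do
not depend on the choice of the Frobenius lift on $R_0$.

The dual of a module $N$ is denoted by $N^\vee$.

\begin{lemma}
\label{Le-M}
Let $T$ be a crystalline $\ZZ_p$-local system on $X_\eta$ with weights
in $[0,r]$, let $\MMM$ be its analytic $F$-crystal, and let
$M=\Gamma(U_\Lambda,\MMM_\Lambda)$.
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item
The $\Lambda$-module $M$ is finite and reflexive. There are linear maps
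$\varphi^*M\to M\to\varphi^*M$ with composition $E^r$.
\item
If $h_0,h_1:\Lambda\to B$ are two morphisms of prisms over $X$, the
$B$-modules $h_0^*M$ and $h_1^*M$ are isomorphic.
\item
$T$ has good reduction if and only if $M$, or equivalently $M^\vee$,
is projective.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement of $U_\Lambda$ has codimension two, so $M$ is the double
dual of any finite module which extends $\MMM_\Lambda$. Taking sections
over $U_\Lambda$ commutes with flat base change. For the flat map
$\varphi$ this gives (i). For the flat maps $p_i$ it shows that the
descent datum of $\MMM_\Lambda$ induces a descent datum
$p_1^*M\cong p_2^*M$. Its base change under the map $\Lambda^{(1)}\to B$
defined by $(h_0,h_1)$ gives (ii). If $M$ is projective, the descent
datum defines an $F$-crystal in finite projective modules which extends
$\MMM$. Conversely, the value of such an extension on $\Lambda$ is
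reflexive and hence equal to $M$.
\end{proof}

For $X=\Spf\OOO_K$ we have $\Lambda=\FS$, a regular local ring of
dimension two. Here reflexive modules are free, so every $T$ has good
reduction, in accordance with \cite{BS-Crystalline}.

\section{Factorisation through free modules}
\label{Se-free}

Let $N$ be a module over a ring $B$. We say that $y\in B$ \emph{stably
annihilates} $N$ if the endomorphism $y\cdot\id_N$ factors through a
finite free module. These elements form an ideal, and the property is
preserved by arbitrary base change.

\begin{lemma}
\label{Le-syzygy}
Let $N_0$ and $N_1$ be finite $B$-modules, both stably annihilated by a
non-zero divisor $y\in B$, such that $N_0/yN_0\cong N_1/yN_1$. Let
$\Omega_0$ be the kernel of a surjection from a finite free module to
$N_0$. Then $N_1^\vee$ is a direct summand of
$\Omega_0^\vee\oplus N_0^\vee\oplus B^l$ for some $l$.
\end{lemma}

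\begin{proof}
Choose surjections $\rho_i:F_i\to N_i$ with $F_i$ finite free and with
kernel $\Omega_i$, and let $\Omega_i'=\rho_i^{-1}(yN_i)$. The assumption
gives $\sigma_i:N_i\to F_i$ with $\rho_i\sigma_i=y$. Since $F_i$ has no
$y$-torsion, $\sigma_i$ vanishes on the $y$-torsion $N_i[y]$. Thus
$yx\mapsto\sigma_i(x)$ is a well-defined section of $\Omega_i'\to yN_i$,
and
\[
\Omega_i'\cong\Omega_i\oplus N_i/N_i[y];\qquad
(\Omega_i')^\vee\cong\Omega_i^\vee\oplus N_i^\vee.
\]
Now $\Omega_i'$ is the kernel of $F_i\to N_i/yN_i$, so Schanuel's lemma
gives $\Omega_1'\oplus F_0\cong\Omega_0'\oplus F_1$. The assertion
follows by passing to the duals.
\end{proof}

Let $C$ be the completion of an algebraic closure of $K$, let
$A=W(\OOO_C^\flat)$, and let $\theta:A\to\OOO_C$ be the usual map.
Choose $\pi^\flat=(\pi,\pi^{1/p},\dots)$ and
$\zeta^\flat=(\zeta_p,\zeta_{p^2},\dots)$ in $\OOO_C^\flat$, where
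$\zeta_p$ is a primitive $p$-th root of unity. The $W$-linear
homomorphism $\FS\to A$ with $u\mapsto[\pi^\flat]$ commutes with
$\varphi$ and is faithfully flat; see \cite[Lemma 4.30]{BMS}. We put
\[
\mu=[\zeta^\flat]-1.
\]
This is the element $\varphi^{-1}(\mu)$ of \cite{BMS}. Both $E$ and
$\varphi(\mu)/\mu$ generate the kernel of $\theta$, so
\begin{equation}
\label{Eq-mu}
\varphi(\mu)A=E\mu A;\qquad\theta(\mu)=\zeta_p-1.
\end{equation}

\begin{lemma}
\label{Le-mu}
Let $\Fa\subset\FS$ be an ideal which contains a power of $(p,u)$ such
that $E^r\Fa\subset\varphi(\Fa)\FS$. Then $\mu^r\in\Fa A$.
\end{lemma}

\begin{proof}
The ideal $\Fb=\Fa A$ satisfies $E^r\Fb\subset\varphi(\Fb)$, where
$\varphi$ is now an automorphism of $A$. If $y\mu^r\in\Fb$, then
$y\varphi(\mu^r)\in\varphi(\Fb)$ by \eqref{Eq-mu}, and thus
$\varphi^{-1}(y)\mu^r\in\Fb$. We start with a power $y=u^l\in\Fa$ and
find that the class of $\mu^r$ in $A/\Fb$ is annihilated by
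$[\pi^\flat]^{l/p^j}$ for all $j$. Since $A$ is flat over $\FS$, the
module $A/\Fb$ has a finite filtration with quotients
$A/(p,u)=\OOO_C^\flat/\pi^\flat$. No non-zero element of this ring is
annihilated by all $(\pi^\flat)^{l/p^j}$. Hence the class of $\mu^r$ is
zero.
\end{proof}

\begin{prop}
\label{Pr-stable}
Let $M$ be as in Lemma \ref{Le-M}. For every $A$-algebra $B$ and every
homomorphism of $\FS$-algebras $h:\Lambda\to B$, the $B$-module $h^*M$
is stably annihilated by $\mu^r$.
\end{prop}

\begin{proof}
Let $\Fa$ be the ideal of all elements of $\FS$ which stably annihilate
the $\Lambda$-module $M$. It suffices to verify the hypotheses of Lemma
\ref{Le-mu}. The ideal $\Fa$ is the annihilator in $\FS$ of the class of
$\id_M$ in
\[
Q=\Coker\bigl(M^\vee\otimes_\Lambda M\to\End_\Lambda(M)\bigr).
\]
Since $M$ is locally free on $U_\Lambda$, the finite $\Lambda$-module
$Q$ is annihilated by a power of $(p,u)$. The formation of $Q$ commutes
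with flat base change. Moreover the two maps
\[
\FS/\varphi(\Fa)\FS=\FS\otimes_{\varphi,\FS}\FS/\Fa
\longrightarrow\FS\otimes_{\varphi,\FS}Q
\longrightarrow\Lambda\otimes_{\varphi,\Lambda}Q
\]
are injective, because $\varphi:\FS\to\FS$ is flat and the relative
Frobenius of $\Lambda$ is faithfully flat. Therefore $\varphi(\Fa)\FS$
is the ideal of all elements of $\FS$ which stably annihilate
$\varphi^*M$. For $y\in\Fa$, the endomorphism $E^ry$ of $\varphi^*M$
factors through $y\cdot\id_M$ by Lemma \ref{Le-M} (i). Thus
$E^r\Fa\subset\varphi(\Fa)\FS$.
\end{proof}

\section{Good reduction on tubes}
\label{Se-tubes}

Let $Z\subset X$ be a closed formal subscheme, smooth over $\OOO_K$,
with ideal sheaf $\III$, and let $c\ne0$ lie in the maximal ideal of
$\OOO_K$. The \emph{tube} $X(Z,c)$ is the formal spectrum of the
$p$-adic completion of $\OOO_X[\III/c]$. It is smooth over $\OOO_K$.
A morphism from a flat formal $\OOO_K$-scheme to $X$ lifts to $X(Z,c)$
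if and only if it factors through $Z$ modulo $c$.

\begin{prop}
\label{Pr-tube}
Let $T$ be a crystalline $\ZZ_p$-local system on $X_\eta$ with weights
in $[0,r]$, where $r\ge1$, and let $|c|\le p^{-r/(p-1)}$. If $T$ has
good reduction on $Z$, then it has good reduction on $X(Z,c)$.
\end{prop}

\begin{proof}
We can assume that $c=\pi^a$, that $T$ has constant rank $h$, and that
$X=\Spf R$ has \'etale coordinates $z_1,\dots,z_m,t_1,\dots,t_n$ such
that $Z$ is defined by the $t_i$. Let $\Lambda$ and $M$ be as in Section
\ref{Se-crystals}. The corresponding rings for $Z$ and for $X(Z,c)$ are
\[
\Lambda_0=\Lambda/(t_1,\dots,t_n);\qquad
\Lambda'=\Lambda_0\langle s_1,\dots,s_n\rangle,
\]
where the brackets denote the $(p,u)$-adic completion and
$\varphi(s_i)=s_i^p$. Let $h_0$ be the composition
$\Lambda\to\Lambda_0\to\Lambda'$. By \'etaleness there is a unique
homomorphism of $\FS$-algebras
\[
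h_1:\Lambda\to\Lambda';\qquad h_1(z_j)=z_j,\quad h_1(t_i)=u^as_i
\]
which is congruent to $h_0$ modulo $u^a$. By uniqueness it commutes with
$\varphi$, and modulo $E$ it induces the morphism $X(Z,c)\to X$. Put
\[
N=\Lambda_0\otimes_\Lambda M;\qquad L=(h_1^*M)^\vee.
\]
The modules of Lemma \ref{Le-M} for $Z$ and for $X(Z,c)$ are the double
duals of $N$ and of $h_1^*M$. So we know that $N^\vee$ is projective of
rank $h$, and we have to show that $L$ is projective.

Let $B$ be the $(p,u)$-adic completion of $A\otimes_\FS\Lambda'$, with
its natural $\delta$-structure. The map $\Lambda'\to B$ is faithfully
flat modulo all powers of $(p,u)$. Since $\Lambda'$ is noetherian and
$(p,u)$ lies in its radical, it is faithfully flat; see
\cite[Tag 0912]{Stacks}. As an $\FS$-module, $\Lambda'$ is the completion
of a free module, so $B$ is the completion of a free $A$-module. Hence
$p$, $E$, and $\mu$ are non-zero divisors in $B$, and $\mu$ is a
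non-zero divisor in $B/p$ and in $B/E$. It follows that $p$ and $E$ are
non-zero divisors in
\[
\bar B=B/\mu^rB.
\]
The ideal $\mu^rB$ is stable under $\varphi$ by \eqref{Eq-mu}, and thus
under $\delta$ because $\bar B$ has no $p$-torsion. The ring $\bar B$ is
derived $(p,E)$-complete, and $\bar B/E$ is an algebra over
$\OOO_C/(\zeta_p-1)^r$. Thus $(\bar B,E)$ is a bounded prism.

By the bound on $|c|$, the element $\pi^a$ is zero in $\bar B/E$. So
$h_0$ and $h_1$ induce the same map $R\to\bar B/E$, which means that
they define two morphisms $\Lambda\to\bar B$ of prisms over $X$. By
Lemma \ref{Le-M} (ii) the $B$-modules
$N_i=B\otimes_{\Lambda'}h_i^*M$ for $i=0,1$ are isomorphic modulo
$\mu^r$. By Proposition \ref{Pr-stable} they are stably annihilated by
$\mu^r$. Let $\Omega$ be the kernel of a surjection from a finite free
$\Lambda_0$-module to $N$. Since kernels and duals of finite modules
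over noetherian rings commute with flat base change, Lemma
\ref{Le-syzygy} shows that
\begin{equation}
\label{Eq-summand}
B\otimes_{\Lambda'}L\ \text{ is a direct summand of }\
B\otimes_{\Lambda_0}P,
\end{equation}
where $P=\Omega^\vee\oplus N^\vee\oplus\Lambda_0^l$ for some $l$.

We reduce \eqref{Eq-summand} in two ways. First we divide by the ideal
$(s)=(s_1,\dots,s_n)$. The sequence $p,u$ is regular on $P$ because $P$
is a dual module, and $B/(s)$ is faithfully flat over $\Lambda_0$. Hence
$p,u$ is regular on $L/(s)L$, so this module is equal to its module of
sections over $U_{\Lambda_0}$. On this open set it agrees with $N^\vee$.
We conclude that $L/(s)L=N^\vee$ is projective of rank $h$.

Next let $\kappa$ be the residue field of a maximal ideal of
$\Lambda_0$. By \eqref{Eq-summand}, the module
$\kappa\otimes_{\Lambda_0}L$ over the polynomial ring
$\kappa\otimes_{\Lambda_0}\Lambda'=\kappa[s_1,\dots,s_n]$ becomes a
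direct summand of a finite free module after a faithfully flat base
change. Thus it is projective, and its rank is $h$ since this holds at
$s=0$. It follows that the fibre of $L$ at every maximal ideal of
$\Lambda'$ has dimension $h$. Since $\Lambda'$ is reduced and $L$ has
generic rank $h$, the module $L$ is projective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-A}]
The maps $f_0$ and $f_1$ agree on the underlying spaces, so we can
assume that $X$ and $Y$ are affine. Let $X'=Y\times X$ and let
$Z\subset X'$ be the graph of $f_0$. If $f_0^*T$ has good reduction, the
pull-back of $T$ has good reduction on $X'(Z,c)$ by Proposition
\ref{Pr-tube}. The graph of $f_1$ lifts to a morphism $Y\to X'(Z,c)$, so
$f_1^*T$ has good reduction as well. The converse holds by symmetry. The
assertion on polydiscs is the case $Z=\Spf\OOO_K$ of Proposition
\ref{Pr-tube}, in which the hypothesis on $Z$ is automatic.
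\end{proof}

\section{Examples in all weights}
\label{Se-examples}

In this section $X=\Spf R$ with $R=\OOO_K\langle t\rangle$, so that
$\Lambda=W\langle t\rangle[[u]]$. We write $U=U_\Lambda$.

\begin{prop}
\label{Pr-example}
Let $r\ge1$, $g\ge2$, and $\alpha\ge1$ be integers with
\begin{equation}
\label{Eq-alpha}
\alpha\le re\Bigl(\frac1p+\frac1{p^2}+\dots+\frac1{p^{g-1}}\Bigr).
\end{equation}
There is a crystalline $\ZZ_p$-local system $T$ of rank $2g$ on $X_\eta$
with weights in $[0,r]$ which has good reduction on the closed disc of
radius $|\pi^a|$ around zero if and only if $a\ge\alpha$. Moreover $T$
is isogenous to a local system with good reduction on $X$.
\end{prop}

Every positive integer $\alpha<re/(p-1)$ satisfies \eqref{Eq-alpha} for
large $g$. Thus Theorem \ref{Th-B} follows by taking $\alpha=a+1$.

\subsection{The Frobenius module}

Let $E_i=\varphi^i(E)$. This is an Eisenstein polynomial of degree
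$ep^i$. So $\FS/E_i$ is a discrete valuation ring with uniformiser $u$,
in which $E_j$ has valuation $ep^j$ for $j<i$. The divisors
$D_i=\Spec(\Lambda/E_i)[1/p]$ in $U$ are pairwise disjoint. For a
function $f$ on $D_i$ we define a vector bundle of rank two on $U$ by
\[
\VVV_i(f)=\{(x,y)\in\OOO_U^2\mid x=fy\text{ on }D_i\}.
\]
Its sections are viewed as column vectors. We have
$\varphi^*\VVV_i(f)=\VVV_{i+1}(\varphi(f))$. Let us call $f$
\emph{integral} if it is the image of some $F\in\Lambda$. In that case
$\VVV_i(f)$ is free with basis $(E_i,0)$ and $(F,1)$.

We define functions $f_i$ on $D_i$ for $0\le i\le g-1$ by
\[
f_0=t/u^\alpha;\qquad
f_i=E^r\varphi(f_{i-1})
=(E_0\cdots E_{i-1})^r\,u^{-\alpha p^i}\,t^{p^i},
\]
and put $\VVV_i=\VVV_i(f_i)$. The coefficient of $t^{p^i}$ has valuation
$re(1+\dots+p^{i-1})-\alpha p^i$. Hence $f_{g-1}$ is integral by
\eqref{Eq-alpha}. We choose a lift $F\in\Lambda$ of $f_{g-1}$ and get an
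isomorphism
\[
S=\begin{pmatrix}E_{g-1}&F\\0&1\end{pmatrix}:
\OOO_U^2\xrightarrow\sim\VVV_{g-1}.
\]
Consider the maps
\begin{align*}
\Phi_0&=E\cdot\varphi(S)^{-1}:\varphi^*\VVV_{g-1}\to\VVV_0,\\
\Phi_i&=\diag(E^r,1):\varphi^*\VVV_{i-1}\to\VVV_i
\qquad(1\le i\le g-1).
\end{align*}
They are bijective outside $D_0$. The cokernel of $\Phi_0$ is
$\VVV_0/E\OOO_U^2$, which is annihilated by $E$. For $i\ge1$ the source
and the target of $\Phi_i$ are equal to $\OOO_U^2$ near $D_0$, so the
cokernel is annihilated by $E^r$. Thus
$\VVV=\VVV_0\oplus\dots\oplus\VVV_{g-1}$ carries a Frobenius $\Phi$ of
height $\le r$.

\subsection{The descent datum}

Let $J\subset\Lambda^{(m)}$ be the kernel of the diagonal map
$\Delta:\Lambda^{(m)}\to\Lambda$. It is closed and stable under
$\varphi$. The ideal generated by $p_j(E_i)$ does not depend on $j$, so
we omit $p_j$ when only this ideal matters. The following is known; see
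\cite[\S5.2]{ALB} and \cite{Ito} for the case of power series rings.

\begin{lemma}
\label{Le-J}
We have $\varphi(J)\subset EJ$.
\end{lemma}

\begin{proof}
Let $\beta:\Lambda^{(m)}\to\Lambda^{(m)}/E$ be the reduction of
$\varphi$. We claim that $\beta=\beta p_1\Delta$. The two homomorphisms
agree on the image of each $p_j$, because $p_j$ commutes with $\varphi$
and all $p_j$ agree modulo $E$. The prismatic envelope $\Lambda^{(m)}$
is topologically generated as a $\delta$-ring by these images and by
fractions $w=(p_j(x)-p_1(x))/p_1(E)$ with $x\in\Lambda$. The ring
$\Lambda^{(m)}/E$ is $p$-adically complete and has no $p$-torsion, and
$\beta(p_1(E_i))$ is the non-zero element $E_{i+1}(\pi)$ of $\OOO_K$.
Since $\varphi^i(w)\,p_1(E_i)$ is a difference of elements in the
images of $p_j$ and $p_1$, the two homomorphisms agree on all
$\varphi^i(w)$. Hence they agree on all $\delta^i(w)$, which are
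polynomials in the $\varphi^l(w)$ over $\ZZ[1/p]$. This proves the
claim. It follows that $\varphi(J)\subset E\Lambda^{(m)}\cap J$, and
the intersection is $EJ$ since $E$ is a non-zero divisor in $\Lambda$.
\end{proof}

In particular the elements of $J$ are nilpotent modulo $(p,E)$, so the
upper triangular $2\times2$ matrices over $\Lambda^{(m)}$ which are
congruent to $1$ modulo $J$ form a group $\Gamma$.

\begin{lemma}
\label{Le-descent}
The bundle $\VVV$ carries a descent datum which is compatible
with~$\Phi$.
\end{lemma}

\begin{proof}
We fix two of the maps $p_j:\Lambda\to\Lambda^{(m)}$ and denote the base
change under them by $x\mapsto x'$ and $x\mapsto x''$. Then
$E''=\eta E'$ with $\eta\in1+J$. Given $\gamma\in\Gamma$ we define
matrices $\gamma_0,\dots,\gamma_{g-1}$ by
\[
\gamma_0=\eta\,\varphi(\gamma);\qquad
\gamma_i=\diag(E'',1)^r\,\varphi(\gamma_{i-1})\,\diag(E',1)^{-r}.
\]
They lie in $\Gamma$ because $\gamma$ is upper triangular.

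We claim that $\gamma_i$ maps $\VVV_i'$ isomorphically to $\VVV_i''$.
For $i=0$ this holds since $f_0'=f_0''$ and since $\gamma_0$ is a scalar
modulo $E$ by Lemma \ref{Le-J}. Let $i\ge1$. Where $E$ is invertible,
$\Phi_i$ is bijective, and the claim follows by induction. Where $E_i$
is invertible, both bundles are equal to $\OOO^2$. These two open sets
cover $U_{\Lambda^{(m)}}$, which proves the claim.

It follows that
\[
\Psi(\gamma)=(S'')^{-1}\gamma_{g-1}S'
\]
is an automorphism of $\OOO^2$ over $U_{\Lambda^{(m)}}$. The ring of
functions on this scheme is $\Lambda^{(m)}$ by flatness, so
$\Psi(\gamma)$ is a matrix over $\Lambda^{(m)}$. Write
$\gamma=\left(\begin{smallmatrix}x&y\\0&z\end{smallmatrix}\right)$ and
$\Psi(\gamma)=
\left(\begin{smallmatrix}x_1&y_1\\0&z_1\end{smallmatrix}\right)$,
and let $\lambda=(\eta\varphi(\eta)\cdots\varphi^{g-2}(\eta))^r$.
The definitions give
\begin{equation}
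\label{Eq-Psi}
\begin{gathered}
x_1=\lambda\,\varphi^g(x);\qquad
z_1=\varphi^{g-1}(\eta)\,\varphi^g(z);\\
E_{g-1}'\,y_1=\lambda F'\varphi^g(x)-F''\varphi^g(z)
+(E_0''\cdots E_{g-2}'')^r\,\varphi^g(y).
\end{gathered}
\end{equation}
By applying $\Delta$ we see that $\Psi(\gamma)\in\Gamma$.

Let $\Fn=(p,E)$, an ideal stable under $\varphi$. Lemma \ref{Le-J} gives
\[
\varphi^g(\Fn^lJ)\subset E_0\cdots E_{g-1}\,\Fn^lJ.
\]
Since $g\ge2$ and since $E'_{g-1}$ is a non-zero divisor,
\eqref{Eq-Psi} shows that $\Psi$ maps elements of $\Gamma$ which are
congruent modulo $\Fn^lJ$ to elements which are congruent modulo
$\Fn^{l+1}J$. Hence $\Psi$ has at most one fixed point, and the sequence
$\Psi^l(1)$ converges $\Fn$-adically to some $\gamma\in\Gamma$. By
passing to the limit in \eqref{Eq-Psi} we get $\Psi(\gamma)=\gamma$.

For this $\gamma$ the isomorphism
$\bigoplus\gamma_i:\VVV'\to\VVV''$ commutes with $\Phi$. Indeed, for
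$\Phi_i$ with $i\ge1$ this is the definition of $\gamma_i$, and for
$\Phi_0$ it follows from $\Psi(\gamma)=\gamma$. We take $m=1$ to define
the descent datum. For $m=2$, let $\Psi_{jl}$ be the operator associated
to $(p_j,p_l)$. By construction we have
$\Psi_{23}(\tilde\gamma)\Psi_{12}(\gamma)=\Psi_{13}(\tilde\gamma\gamma)$.
So the product of the fixed points of $\Psi_{23}$ and $\Psi_{12}$ is the
unique fixed point of $\Psi_{13}$, which gives the cocycle condition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pr-example}]
By Lemma \ref{Le-descent}, the bundle $\VVV$ defines an analytic
prismatic $F$-crystal of height $\le r$ on $X$. Let $T$ be its \'etale
realisation. The restriction of $T$ to the disc of radius $|\pi^a|$
corresponds to the base change of $\VVV$ under
\[
\Lambda\to\Lambda'=W\langle s\rangle[[u]];\qquad t\mapsto u^as.
\]
If $a\ge\alpha$, all $f_i$ become integral, so $\VVV$ becomes free.
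If $a<\alpha$, the module of sections of the base change of $\VVV_0$ is
the kernel of
\[
(\Lambda')^2\to\Lambda'/E=\OOO_K\langle s\rangle;\qquad
(x,y)\mapsto\pi^{\alpha-a}x-sy.
\]
The image is the ideal $\Fj=(\pi^{\alpha-a},s)$. If the kernel were
projective, the $\Lambda'$-module $\Fj$ would have projective dimension
$\le1$, and $\OOO_K\langle s\rangle/\Fj$ would have projective dimension
$\le2$. This is impossible for a non-zero module of finite length
supported at the maximal ideal $(p,u,s)$ of height three. Thus the first
assertion follows from Lemma \ref{Le-M} (iii).

The whole construction can be repeated with $p^lf_i$ and $p^lF$ in place
of $f_i$ and $F$. This multiplies the entry $y$ of the fixed point of
\eqref{Eq-Psi} by $p^l$. Therefore the maps
$\diag(p^l,1):\VVV_i(f_i)\to\VVV_i(p^lf_i)$ define an isogeny of
analytic $F$-crystals. For large $l$ all $p^lf_i$ are integral, and then
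the target has good reduction on $X$.
\end{proof}

\section{Abelian varieties}
\label{Se-abelian}

We use Tate's theorem \cite[Theorem 4]{Tate}: over a noetherian normal
domain whose fraction field has characteristic zero, the Tate module is
a fully faithful functor on $p$-divisible groups.

\begin{lemma}
\label{Le-extend}
Let $f:X_\eta\to(\AAA_g)_\eta$ be a rigid analytic map and let $T$ be
the pull-back of the $p$-adic Tate module of the universal abelian
scheme. Then $T$ is crystalline with weights in $[0,1]$. The map $f$
extends to a morphism $X\to\AAA_g$ if and only if $T$ has good reduction
on $X$.
\end{lemma}

\begin{proof}
At every classical point, $T$ is crystalline with weights in $[0,1]$.
Since $X$ is smooth it follows that $T$ is crystalline, by Guo and Yang
\cite{Guo-Yang}; see also \cite[Theorem D]{Guo}. If $f$ extends, $T$ is
a Tate module.

Conversely assume that $T=T_p(G)$ for a $p$-divisible group $G$ over
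$X$. Extensions of $f$ are unique, so we can assume that $X$ is affine.
By Raynaud's theory of formal models \cite{BL}, $f$ extends to
$\tilde f:Y\to\AAA_g$ where $q:Y\to X$ is the normalisation of an
admissible blow-up. Since $X$ is normal, $q_*\OOO_Y=\OOO_X$, and $q$ has
connected fibres. Tate's theorem, applied on the affine open subsets of
$Y$, identifies $q^*G$ with the pull-back under $\tilde f$ of the
universal $p$-divisible group. Hence the pull-back of the Hodge line
bundle $\omega$ is trivial on the fibres of $q$. These fibres are proper
and connected, and $\omega$ is ample by \cite[V.2.5]{Faltings-Chai}, so
$\tilde f$ maps each fibre to a point. Since $q$ is closed, each closed
point of $X$ has an open neighbourhood $X'$ such that
$\tilde f(q^{-1}X')$ lies in an affine open subset $V$ of $\AAA_g$. The
homomorphism $\OOO(V)\to\OOO(q^{-1}X')=\OOO(X')$ is the required
extension over $X'$.
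\end{proof}

Together with Proposition \ref{Pr-tube} this gives the following.

\begin{prop}
\label{Pr-Siegel}
Let $f:X_\eta\to(\AAA_g)_\eta$ be a rigid analytic map, let $Z\subset X$
be a smooth closed formal subscheme, and let $0<|c|\le p^{-1/(p-1)}$.
If $f$ extends over $Z$, for example if $Z=\Spf\OOO_K$, then $f$ extends
over $X(Z,c)$.
\qed
\end{prop}

\begin{proof}[Proof of Theorem \ref{Th-C}]
After a finite extension of $K$ we can assume that $y,z\in X(\OOO_K)$
and that $c=\zeta_p-1$ lies in $K$. If $d(y,z)\ge|c|$ the inequality is
trivial. Otherwise $y$ and $z$ lift to points of $X(y,c)$ at distance
$d(y,z)/|c|$. By Proposition \ref{Pr-Siegel}, $f$ extends over $X(y,c)$.
A morphism of formal schemes does not increase distances, so the
inequality follows.

Let us show that the constant is optimal. Let $k$ be algebraically
closed and let $a\ge1$ with $a+1<e/(p-1)$. We take $T$ as in Proposition
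\ref{Pr-example} with $r=1$ and $\alpha=a+1$. By the last assertion of
that proposition there is a $p$-divisible group $G$ over
$\OOO_K\langle t\rangle$ such that
\[
T_p(G)\subset T\subset p^{-l}T_p(G)
\]
for some $l$. The quotient $T/T_p(G)$ defines a subgroup $H$ of the
generic fibre of $G[p^l]$. By Raynaud's theorem \cite[3.1.1]{BBM}, over
an affine open neighbourhood $X=\Spf R$ of the origin $x$ in
$\Spf\OOO_K\langle t\rangle$, the group $G[p^l]$ is a closed subgroup of
a projective abelian scheme $A_0$. Let $A_1$ be the quotient of the
generic fibre of $A_0$ by $H$. This is a polarisable abelian scheme over
$R[1/p]$ with good reduction at all classical points. By Zarhin's trick
\cite[IX.1]{Moret-Bailly}, $(A_1\times A_1^\vee)^4$ has a principal
polarisation. Its prime-to-$p$ torsion extends to a finite \'etale group
scheme over $R$. So after replacing $X$ by a finite \'etale covering and
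lifting $x$, we can choose a level structure and obtain a map
$f:X_\eta\to(\AAA_g)_\eta$ with $g=8\dim A_1$. These changes of $X$ do
not change the disc $X(x,\pi^a)=\Spf\OOO_K\langle s\rangle$.

Assume that $f$ extends over this disc. Then $T_p(A_1)$ becomes a direct
summand of a Tate module over $\OOO_K\langle s\rangle$. By Tate's
theorem it is the Tate module of a $p$-divisible group $G_1$, and the
quotient map extends to a homomorphism $A_0[p^\infty]\to G_1$. The
multiplication by $p^l$ factors through this homomorphism, so it is an
isogeny. Its kernel $\tilde H$ is finite flat with generic fibre $H$,
and thus it is a closed subgroup of $G[p^l]$. The Tate module of
$G/\tilde H$ is $T$, which contradicts Proposition \ref{Pr-example}.
Hence $f$ does not extend.

Now let $C_0$ be a Lipschitz constant for $f$. If $C_0|\pi^a|<1$, all
classical points of the disc have the same image in the special fibre of
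$\AAA_g$. Then $f$ maps the disc to the generic fibre of an affine open
subset $V$, and $\OOO(V)$ maps to the ring of power-bounded functions
$\OOO_K\langle s\rangle$, so $f$ extends. We conclude that
$C_0\ge p^{a/e}$. For large $e$ the quotient $a/e$ can be chosen
arbitrarily close to $1/(p-1)$.
\end{proof}

\end{document}
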